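\documentclass[a4paper]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
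\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\HH}{H}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\title[Algebraicity of Stark--Heegner points]{Algebraicity of Stark--Heegner points for ring class characters of order dividing four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve of conductor $pN$ with $p\nmid N$, and let $K$ be a real quadratic field in which $p$ is inert and all prime divisors of $N$ split.
Let $\chi$ be a ring class character of $K$ of conductor prime to $pN$ with $\chi^4=1$.
We show that Darmon's Stark--Heegner point $P_\chi$ is a global point, and that it is non-zero if and only if $L'(E/K,\chi,1)\neq 0$.
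This removes the sign condition from the theorem of Bertolini and Darmon on genus characters and extends that theorem to fields which are not abelian over $\Q$.
It follows that all Stark--Heegner points of an order are global if its narrow class group is killed by $4$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
This article is about Darmon's conjecture on Stark--Heegner points.
Let $E/\Q$ be an elliptic curve of conductor $pN$ with $p\nmid N$, and let $K$ be a real quadratic field in which $p$ is inert and all prime divisors of $N$ split.
To a ring class character $\chi$ of $K$ of conductor prime to $pN$, Darmon attaches in \cite{Dar} a local point $P_\chi\in E(K_p)\otimes\Q(\chi)$.
He conjectures that it is defined over the field $H_\chi$ cut out by $\chi$, and that it is non-zero exactly when $L'(E/K,\chi,1)\neq0$.
We prove both assertions whenever $\chi^4=1$, with no further hypothesis on $E$, $p$ or $K$ (see Theorem \ref{mainthm}).
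In particular, if the narrow class group of an order is killed by $4$, then each of its Stark--Heegner points has a non-zero multiple that is rational over the narrow ring class field (see Corollary \ref{maincor}).

Let $\sigma$ be the Frobenius of $K_p$ and put $P_\chi^\pm=P_\chi\pm a_p(E)\sigma P_\chi$.
The earlier results concern the plus part:
\begin{enumerate}[1.]
\item For unramified quadratic $\chi$, Bertolini and Darmon prove in \cite{BD2} that $P_\chi^+$ is global if $E$ has a second prime of multiplicative reduction. Longo and Vigni treat a quaternionic variant in \cite{LV}.
\item Mok removes the need for a second prime in \cite{Mok2}, and Longo, Martin and Hu allow ramified quadratic characters in \cite{LMH}.
\item For $\chi^2\neq1$, Darmon and Rotger \cite{DR}, with input from Bertolini, Seveso and Venerucci \cite{BSV}, show under additional hypotheses that $P_\chi^+$ comes from a Selmer class.
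\end{enumerate}
(The introduction of \cite{LMH} does not display the restriction to $P^+_\chi$, but the method is that of \cite{BD2}. We follow the summary in \cite{DR}.)
There are two obstacles to going further.
The derivative along the Hida family of $E$ does not see $P_\chi^-$.
For quadratic $\chi$ one of $P_\chi^\pm$ vanishes for sign reasons, so half of the cases are missed, among them the curve $X_0(11)$ over $\Q(\sqrt2)$ with $\chi=1$.
Moreover, for $\chi^2\neq1$ the field $H_\chi$ is out of reach of Heegner points attached to imaginary quadratic fields.
We proceed in three steps.

The first is a $p$-adic Gross--Zagier formula for $P_\chi^-$, which holds for characters of every order (see Theorem \ref{anti}).
The Hilbert Hida family through $E/K$ has two weight variables, and the second derivative of its $p$-adic $L$-function in the anti-parallel direction is, up to a constant, $\log P_\chi^-\cdot\log P_{\chi^{-1}}^-$.
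One would like to obtain $P_\chi^-$ as a derivative along an anticyclotomic $\Z_p$-extension, but $K$ has none.
We replace it by a limit of ring class characters ramified at auxiliary primes, and then trade the new variable for the anti-parallel weight by means of the improved $p$-adic $L$-function of Greenberg and Stevens \cite{GS}.
The limit is modelled on Taylor--Wiles patching \cite{TW} and is applied to Stickelberger elements of the kind studied in \cite{MT} and \cite{BG}.
Tame ring class characters serve as a deformation variable in the work surveyed in \cite{Notes} as well, and anti-parallel deformations of Hilbert Eisenstein series are central to \cite{DPV}.

Secondly, for quadratic twists of $E$ over a real quadratic field we express the full quadratic term of the $p$-adic $L$-function through a Heegner point on a Shimura curve over that field (see Proposition \ref{heegner}).
In the parallel direction this is the method of \cite{BD1} and \cite{Mok1}.
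Together with the first step it settles all quadratic characters.

Finally, if $\chi$ has order four, then $\Ind_K^\Q\chi$ is also induced from a quadratic character of a second real quadratic field $F$.
We compare the anti-parallel directions of $K$ and $F$ inside the weight space of $KF$ (see Proposition \ref{minus}).
The bilinear form that effects the comparison is a plectic point in the sense of \cite{FG1}; compare \cite{HM} and the factorizations in \cite{FG2}.
One part of Darmon's conjecture stays open in order four: we show that $\Gal(H_\chi/K)$ acts on $P_\chi$ through $\chi$ or $\chi^{-1}$, but we do not decide which.

\subsection*{Notations}
We fix an isomorphism $\C\cong\Qb$ and view number fields as subfields of it.
Let $\Q_{p^2}$ be the unramified quadratic extension of $\Q_p$ and $\sigma$ its Frobenius.
For $z\in\Q_{p^2}$ we put $z^\pm=z\pm\sigma z$.
Norm maps are denoted by $\Nm$.
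Hecke characters of finite order are identified with Galois characters, and the trivial character counts as quadratic.
A character of a totally real field has \emph{sign} $\epsilon\in\{\pm1\}$ if it takes the value $\epsilon$ on every complex conjugation.
We write $\A$, $\A^\infty$ and $\A^{p,\infty}$ for the adeles, the finite adeles and the finite adeles away from $p$ of the base field at hand.

\subsection*{Setup}
\textit{An elliptic curve.}
We keep $E$, $p$, $N$ and $K$ as above and write $a_\ell=a_\ell(E)$.
Let $q\in\Q_p^\times$ be the Tate period and $\log_q$ the branch of the logarithm with $\log_q(q)=0$.
For a finite extension $k$ of $\Q_{p^2}$, Tate's uniformization and $\log_q$ give an isomorphism $\log_E\colon E(k)\otimes\Q\to k$.
On $E(\Q_{p^2})$ we have $\log_E(\sigma P)=a_p\,\sigma\log_E(P)$.
The homomorphisms
\[
\lambda^\pm\colon\Q_{p^2}^\times\longrightarrow\Qb,\qquad a\longmapsto(\log_qa)^\pm
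\]
form a basis of the continuous homomorphisms killing $q$, and $\lambda^-$ is trivial on $\Q_p^\times$.

\textit{A ring class character.}
We fix a ring class character $\chi$ of $K$ of conductor $c$ prime to $pN$ and denote its sign by $\epsilon$.
The root number of $L(E/K,\chi,s)$ is $-1$.
The order of $\chi$ is arbitrary until Section \ref{algebraicity}.

\textit{Base fields.}
We call a totally real abelian number field $F$ \emph{admissible} if it is unramified at $pN$ and either $F=\Q$ or every prime $\p\mid p$ has residue degree two.
We put $F_p=F\otimes\Q_p$ and write $\OO_p$ for its ring of integers.
Let $\pi_F$ be the base change to $F$ of the automorphic representation of $E$.
It is cuspidal of conductor $pN$, and at $p$ it is the twist of the Steinberg representation by an unramified character $\kappa_0$.
Here $\kappa_0(p)=a_p$ if $F=\Q$, and $\kappa_0=1$ otherwise.

\textit{Groups.}
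We put $G=B^\times/F^\times$, where either $B=M_2(F)$ (the \emph{split case}), or $F\neq\Q$ and $B$ is the quaternion algebra ramified exactly at the infinite places (the \emph{definite case}).
We put $d=[F:\Q]$ in the first case and $d=0$ in the second.
We identify $G(\A^\infty)$ with $\PGL_2(\A^\infty)$ and let $G(F)^+$ be the group of elements of totally positive reduced norm.
Let $\UU^p\subseteq G(\A^{p,\infty})$ and $\UU_m\subseteq G(\A^\infty)$ be the subgroups of type $\Gamma_0(N)$ and $\Gamma_0(Np^m)$, and let $Y_m$ be the locally symmetric orbifold of level $\UU_m$.
In the split case we only consider cohomology classes on which $\diag(-1,1)$ acts by $\epsilon$ at every infinite place.

\section{Hida families}
We describe the Hida family through $\pi_F$ as a functional on a family of principal series and compute its first derivative.

\subsection{Principal series}
Let $R$ be a profinite Noetherian $\Z_p$-algebra and $\kappa=\prod_\p\kappa_\p\colon F_p^\times\to R^\times$ a continuous character.
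Let $I(\kappa)$ be the module of continuous functions $f\colon\prod_\p(F_\p^2\setminus\{0\})\to R$ with $f(ax)=\kappa(a)^2f(x)$ for $a\in F_p^\times$.
The group $G(F_p)$ acts on it by
\[
(hf)(x)=\kappa(\det h)f(h^{-1}x).
\]
Let $A(\kappa)$ be the submodule of functions supported on $\{x_1/x_2\in\OO_p\}$, and let $f_0\in A(\kappa)$ be equal to $\kappa(x_2)^2$ on this set.
The module of measures $\mathbb D(\kappa)=\Hom_R(A(\kappa),R)$ defines a local system on $Y_1$.
Its cohomology carries Hecke operators $T_v$ for $v\nmid pN$ and $U_\p$ for $\p\mid p$.
The operator $U_\p$ is given by the matrices $\mat{p}{b}{0}{1}$, $b\in\OO_\p/p$, acting on the function $z\mapsto f(z,1)$ by the substitution $z_\p\mapsto pz_\p+b$.
These data depend only on the restriction of $\kappa$ to $\OO_p^\times$.

If $\kappa$ is trivial on $1+p^m\OO_p$, then $\UU_m$ acts on $f_0$ through a character, which extends $\diag(a,1)\mapsto\kappa(a_p)$ and is again denoted by $\kappa$.
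Evaluation at $f_0$ gives a Hecke equivariant map
\begin{equation}\label{ev}
\HH^i_c(Y_1,\mathbb D(\kappa))\longrightarrow\HH^i_c(Y_m,\kappa).
\end{equation}
For a smooth $\Qb$-valued character $\kappa$ we write $I^\infty(\kappa)$ for the locally constant analogue of $I(\kappa)$.
Consider a non-zero vector in a generic irreducible representation of $G(F_p)$ that transforms by $\kappa$ and has $U_\p$-eigenvalues $\kappa_\p(p)$.
In the Kirillov model it is a multiple of
\begin{equation}\label{kirillov}
y\longmapsto\kappa(y)|y|\,1_{\OO_p}(y),
\end{equation}
and the representation is a constituent of $I^\infty(\kappa)$.

\subsection{Ordinary cohomology}
Let $\Delta$ be the quotient of $\OO_p^\times$ by its torsion subgroup and $\Lambda=\Z_p[[\Delta]]$.
Let $\mathbf H^i$ be the ordinary part of $\HH^i_c(Y_1,\mathbb D(\kappa^{\mathrm{un}}))[1/p]$, where $\kappa^{\mathrm{un}}\colon\OO_p^\times\to\Lambda^\times$ is the tautological character.
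We use Hida's finiteness and control theorems in the following form (see \cite{Hida}, and \cite{KT}, Section 6, for the formulation with complexes).
The ordinary part is finitely generated over $\Lambda$ before inverting $p$.
For every character $\kappa$ of $\Delta$ of finite order there is a Hecke equivariant spectral sequence
\begin{equation}\label{control}
\operatorname{Tor}^\Lambda_i(\mathbf H^j,\kappa)\Longrightarrow\HH_c^{j-i}(Y_m,\kappa)^{\mathrm{ord}}
\end{equation}
whose edge map is induced by \eqref{ev}.
The same holds with $N$ replaced by any divisor of $N\OO_F$.
The next statement is a standard consequence; compare \cite{BDJ}, Section 2.

\begin{Pro}\label{family}
There are a local domain $R\supseteq\Lambda$ finite over $\Lambda$, an extension $\kappa\colon F_p^\times\to R^\times$ of $\kappa^{\mathrm{un}}$, a point $x_0\colon R\to\Z_p$ and a class $\Phi\in\HH^d_c(Y_1,\mathbb D(\kappa))$ with the following properties.
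\begin{enumerate}[(a)]
\item $\Phi$ is an eigenclass for all $T_v$ and for the Atkin--Lehner involution $W_N$, and $U_\p\Phi=\kappa_\p(p)\Phi$.
\item At $x_0$ the character $\kappa$ specializes to $\kappa_0$, and $\Phi$ specializes under \eqref{ev} to a non-zero $\Q$-rational class belonging to $\pi_F$. The map $\Lambda[1/p]\to R[1/p]$ is \'etale at $x_0$.
\item There is $r\in R$ with $r(x_0)\neq0$ such that the following holds. Let $\XX$ be the set of points $x\colon R\to\Qb$ for which $r(x)\ne0$, $\kappa_x$ is smooth and every $\kappa_{x,\p}^2$ is ramified. Then the eigenvalues of $\Phi$ at $x\in\XX$ are those of a cuspidal representation $\Pi_x$ of parallel weight two and prime-to-$p$ conductor $N$ with $\Pi_{x,p}\cong I^\infty(\kappa_x)$.
\end{enumerate}
\end{Pro}
\begin{proof}
Let $\mathbb T$ be the image of $\Lambda[T_v,U_\p]$ in the endomorphisms of $\bigoplus_i\mathbf H^i$.
By \eqref{control} and Nakayama's lemma, the points of $\mathbb T$ above a character $\kappa$ of finite order are the ordinary systems of eigenvalues in $\HH^\bullet_c(Y_m,\kappa)$.
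Let $x_0$ be the point given by $\pi_F$.
The localization of $\HH^\bullet_c(Y_1,\Q_p)$ at $x_0$ is one-dimensional and lies in degree $d$.
Hence \eqref{control} shows that the completion of $\mathbf H^i$ at $x_0$ vanishes for $i\neq d$ and is free of rank one over the completion of $\Lambda[1/p]$ for $i=d$.
So $\mathbb T[1/p]$ is \'etale over $\Lambda[1/p]$ at $x_0$.
Let $R$ be the unique irreducible component of $\mathbb T$ through $x_0$, and let $\kappa_\p(p)$ be the image of $U_\p$.

Choose a class in $\mathbf H^d$ that generates the completion at $x_0$ and is an eigenvector of $W_N$.
By \'etaleness, the kernel of $\mathbb T\otimes_\Lambda R\to R$ is killed by an element that does not vanish at $(x_0,x_0)$.
Multiplying the class by this element and by a suitable scalar gives $\Phi$.

It remains to find $r$.
If $\mathfrak n$ is a proper divisor of $N\OO_F$, then the analogue of $\mathbf H^\bullet$ of level $\mathfrak n$ vanishes locally at $x_0$.
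It is therefore killed by a Hecke operator $r_{\mathfrak n}$ with $r_{\mathfrak n}(x_0)\neq0$.
Now suppose that $\kappa_x$ is smooth and $x$ is not cuspidal.
By \cite{Harder} there is a Hecke character $\phi$ of finite order and of conductor dividing $Np^\infty$ with $T_v(x)=\phi(v)+\phi(v)^{-1}\Nm v$.
Comparing Jacquet modules gives $\phi_\p=\kappa_{x,\p}^{\pm1}$ on $\OO_\p^\times$.
Fix a prime $v=(a)\nmid pN$ with $a$ totally positive and $a\equiv1\bmod N$.
Then $x$ is a zero of the product of the elements $T_v-\kappa'(a)-\kappa'(a)^{-1}\Nm v$, where $\kappa'$ runs through the characters $\prod_\p\kappa_\p^{\pm1}$.
This product does not vanish at $x_0$, by the Hasse bound.
We let $r$ be its product with all the $r_{\mathfrak n}$.
\end{proof}

We put $\Pi_{x_0}=\pi_F$.
The set $\XX$ is Galois stable and Zariski dense, and it stays so if $r$ is multiplied by a non-zero element.
Thus identities in $R\otimes\Qb$ can be checked on $\XX$.

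Let $\widehat R$ be the completion of $R\otimes\Qb$ at $x_0$.
If $F=\Q$, then $\widehat R=\Qb[[u]]$, where $\kappa=\exp(u\log_q)$ on $\Z_p^\times$.
If $F\ne\Q$ we identify each $F_\p$ with $\Q_{p^2}$, using the fixed embedding when $F$ is quadratic.
Then $\widehat R$ is the power series ring in variables $u_{\p,\pm}$ determined by
\[
\kappa_\p=\exp(u_{\p,+}\lambda^++u_{\p,-}\lambda^-)\quad\text{on }\OO_\p^\times.
\]
We put $\mathfrak a_\p=(u_{\p,+},u_{\p,-})$ and drop the index $\p$ if $F$ is quadratic.

\begin{Lem}\label{functorial}
Let $F\to F'$ be an embedding of admissible fields, and let $R$ and $R'$ be attached to $F$ and $F'$, each in the split or the definite case.
There is a homomorphism $R'\to R$ that is compatible with the points $x_0$ and carries $\kappa'$ to $\kappa\circ\Nm$.
After enlarging $r$, it maps each $x\in\XX$ to a point $x'\in\XX'$ such that $\Pi_{x'}$ is the base change of $\Pi_x$.
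\end{Lem}
\begin{proof}
Base change of Satake parameters and the character $\kappa\circ\Nm$ define a map from the abstract Hecke algebra of $F'$ to $R$.
By base change and the Jacquet--Langlands correspondence, its specializations at $\XX$ are points of $\mathbb T'$.
So it factors through $\mathbb T'$.
It factors through $R'$ because $R$ is a domain and only one component passes through $x_0$.
Finally, multiply $r$ by the image of $r'$.
\end{proof}

In particular, we may identify the rings $\widehat R$ of the split and the definite case.

\subsection{Measures on the projective line}
Suppose that $F=\Q$ or that $G$ is definite.
Let $\mathcal D$ be the group of divisors of degree zero on $\PP^1(\Q)$ in the first case and $\mathcal D=\Z$ in the second.
A class in $\HH^d_c$ is then a $G(F)^+$-invariant function on $G(\A^\infty)\times\mathcal D$ that is additive in the second variable.
There is a unique $G(F)^+$-equivariant map
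\[
\mu\colon G(\A^{p,\infty})/\UU^p\times\mathcal D\longrightarrow\Hom_R(I(\kappa),R)
\]
with $\mu(g,D)(hf)=\Phi(hg,D)(f)$ for $h\in G(F_p)$ and $f\in A(\kappa)$.
Indeed, this formula defines a measure on every product of balls in $\PP^1(F_p)$.
The relations $U_\p\Phi=\kappa_\p(p)\Phi$ say that these measures are compatible with restriction, so they glue.
This is the ordinary case of the description of families by principal series in \cite{GR} and \cite{GP}.

Let $\mu_0$ be the specialization of $\mu$ at $x_0$.
As $\kappa_0^2=1$, its values are measures on $\PP^1(F_p)$.
By strong multiplicity one,
\begin{equation}\label{new}
\text{no non-zero class with the $T_v$-eigenvalues of $\pi_F$ is fixed by $\PGL_2(\OO_\p)$.}
\end{equation}
In particular, the measures $\mu_0(g,D)$ have total mass zero.

\begin{Lem}\label{spherical}
Let $G$ be definite and $f\in I(\kappa)$.
If $f$ is fixed modulo $\mathfrak a_\p$ by a conjugate of $\PGL_2(\OO_\p)$, then $\mu(g,1)(f)\in\mathfrak a_\p$ for all $g$.
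\end{Lem}
\begin{proof}
Replace $R$ by its image in $\widehat R/\mathfrak a_\p$ and let $\m$ be the maximal ideal of $\widehat R/\mathfrak a_\p$.
Suppose that $\mu(g,1)(f)\in\m^n$ for all $g$ and all $f$ fixed by a conjugate of $\PGL_2(\OO_\p)$.
For $f$ fixed by $\PGL_2(\OO_\p)$ itself, the function $(h,g)\mapsto\mu(g,1)(hf)\bmod\m^{n+1}$ then depends only on the specialization of $f$ at $x_0$, and it does so continuously.
If this specialization is locally constant, the function is a classical form, and it vanishes by \eqref{new}.
By density it always vanishes.
The claim follows by induction on $n$.
\end{proof}

\subsection{Infinitesimal deformations}\label{infinitesimal}
Suppose that $F=\Q$, or that $F$ is quadratic and $G$ is definite.
Let $k$ be the unramified quadratic extension of the field $F_p$ and $\mathcal H=k\setminus F_p$.

\begin{Def}
A \emph{primitive} of a continuous homomorphism $\lambda\colon k^\times\to\Qb$ is a function $j\colon\mathcal H\times G(\A^{p,\infty})/\UU^p\times\mathcal D\to\Qb$ that is additive in the last variable, has the $T_v$-eigenvalues of $\pi_F$, and satisfies
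\begin{align*}
j(\gamma z,\gamma g,\gamma D)&=\kappa_0(\det\gamma)\,j(z,g,D)\qquad\text{for }\gamma\in G(F)^+,\\
j(z,g,D)-j(z',g,D)&=\int_{\PP^1(F_p)}\lambda\Big(\frac{x_1-zx_2}{x_1-z'x_2}\Big)\,d\mu_0(g,D).
\end{align*}
\end{Def}

\begin{Lem}\label{unique}
Primitives are unique, and the valuation $\ord$ has no primitive.
\end{Lem}
\begin{proof}
Let $j$ be a primitive of $a\cdot\ord$ with $a\in\Qb$.
If $z$ and $z'$ reduce to the same vertex of the Bruhat--Tits tree, the integrand is constant and the integral is zero.
So $j$ depends on $z$ only through its vertex.
After twisting by $\kappa_0\circ\det$ it is a class fixed by $\PGL_2(\OO_p)$, and $j=0$ by \eqref{new}.
For adjacent vertices the integral is $\pm a$ times the measure of the corresponding ball.
Since $\mu_0\neq0$, we get $a=0$.
\end{proof}

Let $F$ be quadratic.
Let $\mathcal S$ be the Shimura curve of Eichler level $N$, taken modulo the centre, of the quaternion algebra over $F$ ramified at $p$ and one real place.
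Let $\mathcal S\to E$ be a modular parametrization, normalized by the Hodge class so that it is Hecke equivariant modulo torsion.
By the theorem of \v Cerednik and Drinfeld \cite{Var}, $\mathcal S_k$ is the quotient by $G(F)$ of the product of Drinfeld's upper half plane with $G(\A^{p,\infty})/\UU^p\times\Z/2$.
The induced map from the Jacobian of this Mumford curve to the Tate curve is multiplicative integration against an integral harmonic cocycle (see \cite{Mok1}, Section 4).
By multiplicity one, and after rescaling the parametrization by a rational number, this cocycle is $\mu_0$ on both copies indexed by $\Z/2$.
The restrictions of the parametrization to the two copies differ by a locally constant function on $\mathcal S$ with cuspidal eigenvalues, so they agree modulo torsion.
Composing with $\log_E$ we obtain a primitive $j$ of $\log_q$.

The following lemma goes back to \cite{BD1} and \cite{BD2}, Theorem 2.5.
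Its last assertion is the relation between families and $\LL$-invariants of \cite{GS}, \cite{GR} and \cite{GP}.

\begin{Lem}\label{derivative}
Let $\partial\colon\widehat R\to\Qb$ be a tangent vector at $x_0$ and $\lambda=\kappa_0^{-1}\partial\kappa\colon F_p^\times\to\Qb$.
For $z\in\mathcal H$ put $f_z(x)=\kappa(\Nm(x_1-zx_2))$.
Then $\partial(\mu(g,D)(f_z))$ is a primitive of $\lambda\circ\Nm$.
Moreover, $\lambda(q)=0$.
\end{Lem}
\begin{proof}
The function $f_z$ specializes to $1$ at $x_0$, so $\mu(g,D)(f_z)$ vanishes there.
For $\gamma\in G(F)$ the function $\gamma f_z$ is $f_{\gamma z}$ times a constant that specializes to $\kappa_0(\det\gamma)$.
This gives the equivariance, and the Hecke property follows in the same way.
The difference formula holds because $\partial(f_z-f_{z'})$ is the required integrand.

Let $F$ be quadratic and write $\lambda\circ\Nm=l\circ\log_q+a\cdot\ord$ with $l\colon k\to\Qb$ linear over $\Q_p$.
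Subtracting $l\circ j$ yields a primitive of $a\cdot\ord$.
Hence $a=0$ by Lemma \ref{unique}, and $\lambda(q)=0$.
The case $F=\Q$ follows by applying Lemma \ref{functorial} to $\Q\subseteq K$.
\end{proof}

Thus the tangent vectors $\partial/\partial u$ and $\partial/\partial u_\pm$ give the homomorphisms $\log_q$ and $\lambda^\pm$ on all of $F_p^\times$.
As $\lambda^-(p)=0$, we have for quadratic $F$
\begin{equation}\label{flat}
\kappa(p)=1+O(u_-^2)\quad\text{on the line }u_+=0.
\end{equation}
For $F=\Q$ we get primitives of $\lambda^+$ and $\lambda^-$, namely
\begin{equation}\label{jpm}
j^+=\frac{\partial}{\partial u}\mu(g,D)(f_z)\Big|_{u=0}\quad\text{and}\quad j^-=\int\lambda^-(x_1-zx_2)\,d\mu_0(g,D).
\end{equation}
So $j=(j^++j^-)/2$ is a primitive of $\log_q$ in this case too.
It takes values in $\Q_{p^2}$, and $j^\pm=j\pm\sigma j$.

\section{P-adic L-functions}
We pair the class $\Phi$ with split and non-split tori.
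Both pairings interpolate the same special values.

\subsection{Special values}
Local constants are formed with the standard additive character $\mathbf e$ of $\Q$, composed with the trace, and with self-dual measures.
For a quasi-character $\nu$ of a $p$-adic field, Tate's local functional equation gives
\begin{equation}\label{gamma}
\gamma(0,\nu^{-1})=\int\nu(y)\mathbf e(y)\,dy.
\end{equation}
The integral is taken over a large ball, and is defined by analytic continuation if it diverges at $0$.
For $x\in\XX\cup\{x_0\}$ and a Hecke character $\psi$ of $F$ of finite order we put
\[
L^*(x,\psi)=L^{(p,\infty)}(\tfrac12,\Pi_x\otimes\psi)\prod_{v\nmid p\infty}\varepsilon(0,\psi_v^{-1})\prod_{\p\mid p}\gamma(0,\kappa_{x,\p}^{-1}\psi_\p^{-1}).
\]
At $x_0$ the factor at $\p$ vanishes if and only if $\kappa_{0,\p}\psi_\p=1$.
If $\psi$ is a character of a quadratic extension $M/F$, we define $L^*(x,\psi)$ by the same formula over $M$, using the base change of $\Pi_x$ and $\kappa_x\circ\Nm$.

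Local constants are inductive up to Langlands' $\lambda$-factors, whose product over all places is $1$ (see \cite{Tate}).
Therefore, for totally real $M$ the number $L^*(x,\psi)$ depends only on $\Ind_M^F\psi$.
Moreover, if $\omega$ is the character of $M/F$ and $\psi$ is a character of $F$, then
\begin{equation}\label{artin}
L^*(x,\psi\circ\Nm)=C\cdot L^*(x,\psi)L^*(x,\psi\omega).
\end{equation}
Here $C=1$ if $M$ is totally real, and $C\neq 0$ depends only on $F$ if $M$ is a CM field.

\subsection{Modular symbols}
Let $G$ be split and let $\ff$ be an ideal prime to $pN$.
For an ideal $\mathfrak g$ let $V(\mathfrak g)$ be the group of unit ideles congruent to $1$ modulo $\mathfrak g$.
Put $h_{\mathfrak g}=\mat{\varpi_{\mathfrak g}}{1}{0}{1}$, where $\varpi_{\mathfrak g}$ is an idele generating $\mathfrak g$ whose components at $p$ are powers of $p$.

Let $R'$ be a profinite $R$-algebra and $\psi\colon F^\times\backslash\A^\times\to R'^\times$ a continuous character of sign $\epsilon$ and of conductor dividing $\ff p^\infty$.
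Assume first that $R'$ is finite, and choose $m\geq1$ such that $\kappa$ and $\psi$ are trivial on $1+p^m\OO_p$.
Let $\varphi$ be the image of $\Phi$ under \eqref{ev}.
Let $h\in G(\A^\infty)$, and let $V$ be an open group of unit ideles such that $h^{-1}\diag(a,1)h$ lies in $\UU_m$ and is mapped to $\psi(a)^{-1}$ by $\kappa$ for all $a\in V$.
Then $\psi(y)\varphi(\diag(y,1)h)$ is a compactly supported class with constant coefficients on the oriented $d$-manifold $F^\times\backslash\A^\times/V$.
We write $\langle h\rangle_V\in R'$ for its integral.

We have $\langle\diag(a,1)hh'\rangle_V=\psi(a)^{-1}\kappa(h')\langle h\rangle_V$ for $h'\in\UU_m$.
If a Hecke operator with coset representatives $t_i$ has eigenvalue $b$ on $\varphi$, then
\begin{equation}\label{hecke}
b\,\langle h\rangle_V=\sum\langle ht_i\rangle_{V_i},
\end{equation}
where the sum runs over the $V$-orbits of the cosets $ht_i\UU_m$ and the $V_i$ are their stabilizers.
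We put
\[
\LL_\ff(\psi)=\kappa(p)^{-m}\langle h_{\ff p^m}\rangle_{V(\ff p^m)}.
\]
This does not depend on $m$, since there is a single orbit in \eqref{hecke} for $U_\p$.
For general $R'$ we pass to the limit over finite quotients.
If $\ff$ is the prime-to-$p$ conductor of $\psi$, we write $\LL_F(\psi)$.

\begin{Lem}\label{formal}
\begin{enumerate}[(a)]
\item If $v\nmid pN\ff$, then $\LL_{\ff v}(\psi)=(T_v-\psi(v)-\psi(v)^{-1})\LL_\ff(\psi)$.
\item $\LL_\ff(\psi^{-1})$ is $\LL_\ff(\psi)$ times a unit of $R'$.
\item Suppose that $p$ is inert in $F$ and that $\kappa\psi_p$ is trivial on $\OO_p^\times$. Put $\LL^\flat_\ff(\psi)=\langle h_\ff\rangle_{V(\ff)}$. Then
\[
\LL_\ff(\psi)=\big(1-(\kappa\psi_p)(p)^{-1}\big)\LL^\flat_\ff(\psi).
\]
\end{enumerate}
\end{Lem}
\begin{proof}
For $T_v$ there are three orbits in \eqref{hecke}, represented by $\diag(\varpi_v,1)$, $\diag(1,\varpi_v)$ and $\mat{\varpi_v}{1}{0}{1}$.
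This gives (a).

The Weyl element $w=\mat0110\in G(F)$ inverts the diagonal torus.
At places not dividing $N$ we have $w\mat{\varpi}{1}{0}{1}=\mat{\varpi}{1}{0}{1}\mat{-1}{0}{\varpi}{1}$.
At places dividing $N$ it is the product of a diagonal matrix and $W_N$, and at infinity it acts by a sign.
So the two elements in (b) differ by a sign and a value of $\psi$.

In (c) the element $\langle h_{\ff p^i}\rangle=\langle h_{\ff p^i}\rangle_{V(\ff p^i)}$ is defined for all $i\geq0$.
By \eqref{hecke} we have $\kappa(p)\langle h_{\ff p^i}\rangle=\langle h_{\ff p^{i+1}}\rangle$ for $i\geq1$, and $\kappa(p)\langle h_\ff\rangle=\psi_p(p)^{-1}\langle h_\ff\rangle+\langle h_{\ff p}\rangle$.
\end{proof}

\begin{Pro}\label{interpolation}
There are numbers $\Omega_F(x)$ for $x\in\XX\cup\{x_0\}$, with $\Omega_F(x_0)\ne0$, such that
\[
\LL_F(\psi)(x)=\Omega_F(x)L^*(x,\psi)
\]
for all $\psi$ of finite order and sign $\epsilon$ that are unramified at $N$.
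\end{Pro}
\begin{proof}
At $x$ the class $\varphi$ is a multiple of the class of the cusp form that is a newvector away from $p$ and is given by \eqref{kirillov} at $p$.
The multiple is non-zero at $x_0$.
So $\langle h\rangle_V$ is a multiple of $\vol(V)^{-1}$ times a global zeta integral at $s=1/2$, which factors into local integrals.
The Archimedean factors are non-zero and depend only on $\epsilon$.
At a finite place the matrix $\mat{\varpi}{1}{0}{1}$ sends a Kirillov function $W$ to $\mathbf e(y)W(\varpi y)$.

For $v\nmid p$ the local integral, divided by the volume of $V_v$, is $\varepsilon(0,\psi_v^{-1})L(\frac12,\Pi_{x,v}\otimes\psi_v)$ times a constant depending only on $F_v$.
For $v\nmid\ff$ this is the defining property of the newvector.
For $v\mid\ff$ only the outermost shell of the support contributes, and it gives the Gauss sum.
At $\p$ the same quotient is $\kappa_{x,\p}(p)^m\int_{p^{-m}\OO_\p}(\kappa_{x,\p}\psi_\p)(y)\mathbf e(y)\,dy$, and we conclude by \eqref{gamma}.
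\end{proof}

\begin{Cor}\label{factorization}
Let $F\to F'$ be an embedding of degree at most two of admissible fields different from $\Q$, and let $\psi$ be a character of $F$ as in Proposition \ref{interpolation}.
The image of $\LL_{F'}(\psi\circ\Nm)$ in $\widehat R$ is a unit times $\prod_\omega\LL_F(\psi\omega)$, where $\omega$ runs through the characters of $F'/F$.
\end{Cor}
\begin{proof}
Fix a prime $\ell\nmid pN$ that is unramified in $F'$.
By Rohrlich's theorem \cite{Roh}, $L(E/F',\xi,1)\neq0$ for all but finitely many Dirichlet characters $\xi$ of $\ell$-power conductor.
Choose one of sign $\epsilon$ with $\xi(p)^2\neq1$, and restrict it to $F$ and $F'$.
Then $\LL_{F'}(\xi)$ and all $\LL_F(\xi\omega)$ are units at $x_0$.
The identity $\LL_{F'}(\psi\circ\Nm)\prod\LL_F(\xi\omega)=\LL_{F'}(\xi)\prod\LL_F(\psi\omega)$ holds on $\XX$ by \eqref{artin}, and hence everywhere.
\end{proof}

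\subsection{Theta elements}\label{thetasec}
Let $M/F$ be a quadratic extension in which all primes dividing $N$ split.
We consider two situations.
Either $F=\Q$ and $M$ is real with $p$ inert, or $G$ is definite and $M$ is a CM field in which no prime above $p$ splits.
Embed $M$ into $B$, put $T=M^\times/F^\times$, and fix an $M_p$-linear identification $F_p^2\cong M_p$.

For an ideal $\cc$ prime to $pN$ choose $g_\cc\in G(\A^{p,\infty})$ as follows.
For $v\nmid pN$ the lattice $g_{\cc,v}\OO_v^2$ has the order of conductor $\cc$ as its ring of multipliers in $M_v$.
For $v\mid N$ the element $g_{\cc,v}$ conjugates the diagonal torus to $T(F_v)$.
Put $U_\cc=T(\A^{p,\infty})\cap g_\cc\UU^pg_\cc^{-1}$ and $\Gamma_\cc=T(F)^+\cap U_\cc$.
In the definite case $\Gamma_\cc$ is finite, and we put $D_\cc=1/\#\Gamma_\cc\in\mathcal D\otimes\Q$.
If $F=\Q$, then $\Gamma_\cc$ is generated by a totally positive unit $\gamma_\cc>1$, and we put $D_\cc=(\gamma_\cc\infty)-(\infty)$.

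Let $\psi$ be a character of finite order of $T(F)\backslash T(\A)/U_\cc$, with values in a finite $\Z_p$-algebra.
The function $f_\psi(z)=\kappa(\Nm z)\psi_p(z)$ on $M_p^\times$ lies in $I(\kappa)$ after extension of scalars, and $tf_\psi=\psi_p(t)^{-1}f_\psi$ for $t\in T(F_p)$.
Hence the sum
\[
\theta_\cc(\psi)=\sum_{t\in T(F)^+\backslash T(\A^{p,\infty})/U_\cc}\psi(t)\,\mu(tg_\cc,D_\cc)(f_\psi)
\]
is well defined.
If $F=\Q$, it does not change when $\infty$ is replaced by another cusp.
We omit $\cc$ if it is the prime-to-$p$ conductor of $\psi$.
In the next proposition it is important that the period does not depend on $M$.

\begin{Pro}\label{waldspurger}
There are numbers $\Omega_F'(x)$ for $x\in\XX\cup\{x_0\}$, with $\Omega'_F(x_0)\ne0$, and for each $M$ an element $b_M\in F_p^\times$ with $\kappa_0(b_M)=1$, such that
\[
\big(\theta(\psi)\theta(\psi^{-1})\big)(x)=\Omega'_F(x)\,\kappa_x(b_M)\,L^*(x,\psi)
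\]
for all $M$ and all $\Qb$-valued $\psi$ as above, of sign $\epsilon$ if $F=\Q$.
\end{Pro}
\begin{proof}
In this proof a constant is a number that is independent of $M$ and $\psi$.
All constants that occur are non-zero at $x_0$.
Let $\omega$ be the character of $M/F$.
Let $d^*t$ be the quotient of the measures $dz/|z|$ on $M_v^\times$ and $da/|a|$ on $F_v^\times$, and put $dt=L(1,\omega_v)d^*t$.

The specialization of $\mu$ at $x$ is an equivariant map from $I^\infty(\kappa_x)$ to the $\Pi_x$-part of cohomology.
So $\theta(\psi)(x)$ is a constant times $\vol(U_\cc T(F_p))^{-1}$ times the $\psi$-period over $T(F)\backslash T(\A)$ of a form in $\Pi_x$.
This form is the $g_\cc$-translate of the newvector away from $p\infty$, and the image of $f_\psi$ at $p$.
If $F=\Q$, we use here that the value of a cuspidal modular symbol on $D_\cc$ is an integral over a closed geodesic, and we conjugate $T(\R)$ to the diagonal torus.
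This introduces a sign that cancels in $\theta(\psi)\theta(\psi^{-1})$.

By Waldspurger's formula (\cite{Wal}; \cite{YZZ}, Theorem 1.4) the product of the two periods is a constant times
\[
L^{(p,\infty)}(\tfrac12,\Pi_{x,M}\otimes\psi)\prod_{v\nmid p\infty}\alpha^\natural_v\prod_{v\mid p\infty}L(1,\omega_v)\alpha_v.
\]
Here $\alpha_v$ is the integral over $T(F_v)$ of the local matrix coefficient against $\psi_v\,dt$, and $\alpha_v^\natural$ is its usual normalization by $L$-factors.
The Archimedean factors are constants.

For $v\nmid p\infty$ our vectors are Gross--Prasad test vectors, and $\alpha_v^\natural/\vol(U_{\cc,v})^2$ is a constant times $|\cc^2\mathfrak d_{M/F}|_v^{-1/2}$, where $\mathfrak d_{M/F}$ is the discriminant (see \cite{CST}, Section 3).
Let $\delta\in M^\times$ have trace zero.
By the theorem of Fr\"ohlich and Queyrut \cite{FQ}, the local root number of $\psi_v$ is $\psi_v(\delta)=\pm1$.
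So the product of the $\varepsilon(0,\psi_w^{-1})$ over $w\mid v$ is a constant times $\psi_v(\delta)|\cc^2\mathfrak d_{M/F}|_v^{-1/2}$.
The product of all $\psi_v(\delta)$ is $1$, and $\psi_\infty(\delta)$ is a constant.
It therefore remains to show for $\p\mid p$ that
\begin{equation}\label{localp}
\frac{L(1,\omega_\p)\alpha_\p}{\vol(T(F_\p))^2}=\text{constant}\cdot\nu(\delta_\p)\gamma(0,\nu^{-1}),\qquad\nu=(\kappa_{x,\p}\circ\Nm)\psi_\p,
\end{equation}
for some $\delta_\p\in M_\p^\times$ of trace zero that is independent of $x$ and $\psi$.
We may then take $b_M=(\Nm\delta_\p)_\p$, which has even valuation if $F=\Q$.

Write $\kappa=\kappa_{x,\p}$.
Up to scalars, the only invariant bilinear form on $I^\infty(\kappa)$ is
\[
(f,f')=\iint_{\PP^1\times\PP^1}f(y)f'(y')\,\kappa(y\wedge y')^{-2}|y\wedge y'|^{-2}\,dy\,dy'.
\]
It is defined by analytic continuation in unramified twists of $\kappa$, and it has no pole when $\kappa^2$ is ramified or trivial.
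Since $f_\psi$ is an eigenvector of $T(F_\p)$, the left side of \eqref{localp} is a constant times $(f_\psi,f_{\psi^{-1}})/\vol(T(F_\p),d^*t)$.

Define $\delta_\p$ by $y\wedge y'=\Tr(y\overline{y'}/\delta_\p)$.
The standard measure on $F_\p^2$ is $|\delta_\p|_{M}^{-1/2}$ times the self-dual measure on $M_\p$.
The substitution $y=\delta_\p zy'$ gives
\[
\frac{(f_\psi,f_{\psi^{-1}})}{\vol(T(F_\p),d^*t)}=\nu(\delta_\p)\int_{T(F_\p)}\frac{\nu(z)|z|_M}{\kappa(\Tr z)^2|\Tr z|^2}\,d^*z.
\]
Now write $\gamma(0,\nu^{-1})$ as an integral over $M_\p$ by \eqref{gamma}, and integrate first along the $F_\p$-lines.
This shows that the last integral equals $\gamma(0,\nu^{-1})/\gamma(0,\kappa^{-2}|\cdot|^{-1})$.
The computation is valid if $|\kappa|=|\cdot|^s$ with $-1<s<-1/2$, and hence in general by continuation.
The denominator is a finite non-zero constant, which proves \eqref{localp}.
\end{proof}

\section{Stark--Heegner points}
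We show that the two weight derivatives of $\LL_K(\chi)$ compute the plus and the minus part of $P_\chi$.

\subsection{Definition}\label{definition}
Take $F=\Q$ and $M=K$ in Section \ref{thetasec}.
We identify $\Q^2$ with $K$.
For $c'$ prime to $pN$ we choose $g_{c'}$ such that $g_{c',\ell}\Z_\ell^2$ is the order of conductor $c'$.
For $\ell\mid N$ we require that it maps the standard basis to the two idempotents of $K\otimes\Q_\ell$.
The ordering of the idempotents determines an ideal $\NN$ with $\OO_K/\NN\cong\Z/N$.
Let $\tau\in\mathcal H$ be the fixed point of $T$ for which $x\mapsto x_1-\tau x_2$ is $K_p$-linear.

The index set of the sum $\theta_{c'}$ is the narrow class group $\mathrm{Cl}^+_{c'}$ of the order of conductor $c'$.
For $t\in\mathrm{Cl}^+_{c'}$ we define $P_t\in E(K_p)\otimes\Q$ by
\[
\log_EP_t=j(\tau,tg_{c'},D_{c'}).
\]
These are Darmon's points of conductor $c'$, sign $\epsilon$ and orientation $\NN$, up to a common rational factor coming from the scaling of $\mu_0$.
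To see this, let $\Gamma\subseteq\mathrm{SL}_2(\Z[1/p])$ be the group of matrices that are upper triangular modulo $N$.
Darmon's indefinite integral (see \cite{BD2}, Section 1) is a $\Gamma$-invariant function of $(z,D)$ with the same difference formula as $j(z,1,D)$.
The two differ by a $\Gamma$-invariant modular symbol.
Such a symbol vanishes on all divisors $(\gamma r)-(r)$ with $\gamma\in\Gamma$, because $\Gamma$ has finite abelianization \cite{Serre}.
Now write $tg_{c'}\in\gamma\UU^p$ with $\gamma\in G(\Q)^+$ and $\ord_p\det\gamma$ even.
Then $P_t$ is the point that Darmon attaches to $\gamma^{-1}\tau$.

For a multiple $c'$ of $c$ we put $P_{\chi,c'}=\sum_t\chi(t)P_t$ and $P_\chi=P_{\chi,c}$.
Further, we put
\[
J_\chi^\pm=\sum_{t\in\mathrm{Cl}^+_c}\chi(t)(\log_EP_t)^\pm\in\Qb.
\]
Since $j$ is a Hecke eigenfunction, the usual norm relations hold; they are obtained by sorting the neighbours of a lattice according to their conductors.
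They show that $P_{\chi,c'}\in\Z[\chi]P_\chi$, and that
\begin{equation}\label{norm}
P_{\chi,c\ell}=(a_\ell-2)P_\chi\quad\text{if $\ell\nmid pNc$ splits completely in $H_\chi$.}
\end{equation}
By \eqref{jpm} we have
\begin{equation}\label{thetaJ}
\theta(\chi)=J_\chi^+u+O(u^2)\quad\text{and}\quad J_\chi^-=\sum_t\chi(t)\,\mu_0(tg_c,D_c)(\lambda^-),
\end{equation}
where $\lambda^-$ is viewed as a function on $K_p^\times/\Q_p^\times=\PP^1(\Q_p)$.

\begin{Lem}\label{symmetry}
There is a sign $w_E$ with $\theta_{c'}(\psi)=w_E\,\psi(\NN)\,\theta_{c'}(\psi^{-1})$ for all $\psi$.
Moreover, $J_\chi^\pm=\pm w_E\,\chi(\NN)J^\pm_{\chi^{-1}}$.
\end{Lem}
\begin{proof}
Let $w\in G(\Q)$ be the conjugation of $K$.
It inverts $T$ and acts on $\mu$ by $\epsilon$.
It maps $f_\psi$ to $f_{\psi^{-1}}$, and $D_{c'}$ to $-D_{c'}$ up to a change of the cusp.
By the choice of $g_{c'}$ we have $wg_{c'}\in ng_{c'}W_N\UU^p$, where $n\in T(\A^{p,\infty})$ represents $\NN$.
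Substituting this in the definition of $\theta_{c'}(\psi)$ gives the first claim.
The second follows from \eqref{thetaJ}, by the first claim for $J^+_\chi$, and by the same substitution and $w\lambda^-=-\lambda^-$ for $J^-_\chi$.
\end{proof}

\subsection{Auxiliary twists}
We compare the periods $\Omega$ and $\Omega'$ by means of twists with non-zero central value.

\begin{Lem}\label{twists}
Let $F\neq\Q$ be admissible with $e$ primes above $p$.
Let $\eta$ be a quadratic character of $F$ of sign $\epsilon$ that is unramified at $N$ and trivial at $p$.
Suppose that $\pi_F\otimes\eta$ has root number $(-1)^e$.
Then there are quadratic characters $\xi$ and $\eta'$ that agree with $\eta$ at all primes dividing $N$ and satisfy:
\begin{enumerate}[(i)]
\item $\xi$ has sign $\epsilon$, and each $\xi_\p$ is ramified and trivial on $\Q_p^\times$;
\item $\eta'$ has sign $-\epsilon$, and each $\eta'_\p$ is unramified and non-trivial;
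\item $L^*(x_0,\xi)\neq0$ and $L^*(x_0,\eta')\neq0$.
\end{enumerate}
\end{Lem}
\begin{proof}
For $\xi_\p$ take the composition of the norm with a ramified quadratic character of $\Q_p^\times$.
Characters with the prescribed local components exist by weak approximation.
For a quadratic character $\phi$ and a finite place $v\nmid N$ the local root number of $\pi_F\otimes\phi$ is $\phi_v(-1)$, unless $v\mid p$ and $\phi_v=1$, in which case it is $-1$.
The Archimedean root numbers do not depend on $\phi$, and $[F:\Q]$ is even.
By the product formula, $\pi_F\otimes\xi$ and $\pi_F\otimes\eta'$ have root number $+1$.
By the theorem of Friedberg and Hoffstein \cite{FH}, each of the two characters can then be chosen, with the same components at $pN\infty$, such that the central value is non-zero.
\end{proof}

\begin{Def}
A \emph{quadratic model} of $\chi$ is a pair $(F,\eta)$ of an admissible quadratic field and a quadratic character of it with $\Ind_F^\Q\eta\cong\Ind_K^\Q\chi$.
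\end{Def}

Lemma \ref{twists} applies to a quadratic model.
Indeed, on $\Ind_K^\Q\chi$ complex conjugation acts by $\epsilon$, the Frobenius at $p$ is an involution, and the root number is $-1$.

If $\chi^2=1$, we take $(F,\eta)=(K,\chi)$.
Suppose that $\chi$ has order four.
Then $\Gal(H_\chi/\Q)$ is dihedral of order eight, complex conjugation is central, and $\sigma$ is a reflection.
The fixed field $L$ of the centre is a real biquadratic field.
Besides $K$ it has exactly one quadratic subfield $F$ in which $p$ is inert.
The group $\Gal(H_\chi/F)$ is of type $(2,2)$, so $\Ind_K^\Q\chi$ restricts to a sum $\eta\oplus\eta^\sigma$ of two distinct quadratic characters.
Thus $(F,\eta)$ is a quadratic model.
The field $L$ is admissible, and the characters of $L/K$ and $L/F$ are $\chi^2$ and $\eta\eta^\sigma$.

\begin{Lem}\label{Kzero}
Let $(F,\eta)$ be a quadratic model of $\chi$ and let $\xi$ be as in Lemma \ref{twists}.
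Then $\Ind_F^\Q\xi\cong\Ind_{K_0}^\Q\chi_0$, where $K_0$ is a real quadratic field satisfying the same hypotheses as $K$, and $\chi_0$ is a ring class character of sign $\epsilon$, unramified at $N$, with $\chi_0^4=1$.
The number $\theta_0=\theta(\chi_0)(x_0)$ lies in $\Q(i)^\times$ and satisfies
\[
\theta_0=\pm\chi(\NN)\overline{\theta_0}\quad\text{and}\quad\LL_F(\xi)(x_0)=C_F|\theta_0|^2,
\]
where $C_F=\Omega_F(x_0)/\Omega'_\Q(x_0)$.
\end{Lem}
\begin{proof}
The representation $\Ind\xi$ takes values in the dihedral subgroup of order eight of $\mathrm O_2(\R)$.
Its determinant is the product of the character of $F/\Q$ and the restriction of $\xi$ to $\A_\Q^\times$.
It is therefore even, and unramified and non-trivial at $p$.
Let $K_0$ be the field it cuts out.
On the Galois group of $K_0$ the representation acts by rotations, so it is induced from a ring class character $\chi_0$ with $\chi_0^4=1$.

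At $\ell\mid N$ the representations $\Ind\xi$ and $\Ind\chi$ are locally isomorphic.
Hence $\ell$ splits in $K_0$, and $\chi_0$ and $\chi$ take the same pair of mutually inverse values on the primes above $\ell$.
So $\chi_0(\NN_0)=\pm\chi(\NN)$, where $\NN_0$ is the analogue of $\NN$ for $K_0$.
Since $\mu_0$ is rational, $\theta_0\in\Q(i)$ and $\overline{\theta_0}=\theta(\chi_0^{-1})(x_0)$.
The first formula is now Lemma \ref{symmetry} for $K_0$.
The second follows from Propositions \ref{interpolation} and \ref{waldspurger}, and it shows that $\theta_0\neq0$.
\end{proof}

The first formula will allow us to extract a square root at the end.
It plays the role of Mok's theorem \cite{Mok2} that certain normalized $L$-values are squares.

\subsection{The parallel direction}
For quadratic $F$ we write $\LL_F(\psi;u_+,u_-)$ for the image of $\LL_F(\psi)$ in $\widehat R$.

\begin{Pro}\label{parallel}
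Let $(F,\eta)$ be $(K,\chi)$ or a quadratic model of $\chi$.
Then
\[
\LL_F(\eta;u,0)=C_F\,J_\chi^+J_{\chi^{-1}}^+\,u^2+O(u^3).
\]
\end{Pro}
\begin{proof}
Choose $\xi$ and $\chi_0$ as in Lemma \ref{Kzero}.
If $(F,\eta)=(K,\chi)$ with $\chi^2\neq1$, apply that lemma instead to any quadratic ring class character of $K$ of sign $\epsilon$ and conductor prime to $pN$.
The map of Lemma \ref{functorial} for $\Q\subseteq F$ is $(u_+,u_-)\mapsto(u,0)$.
By Propositions \ref{interpolation} and \ref{waldspurger} the identity
\[
\LL_F(\eta)\,\theta(\chi_0)\theta(\chi_0^{-1})=\kappa(b_{K_0}/b_K)\,\LL_F(\xi)\,\theta(\chi)\theta(\chi^{-1})
\]
holds on $\XX$, and hence in $\Qb[[u]]$.
We conclude by \eqref{thetaJ} and Lemma \ref{Kzero}.
\end{proof}

\subsection{The anti-parallel direction}
The next lemma provides the substitute for an anticyclotomic $\Z_p$-extension of $K$.
We write $T(\Z_\ell)$ for the image of $(\OO_K\otimes\Z_\ell)^\times$ in $T(\Q_\ell)$.

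\begin{Lem}\label{tame}
There are a non-zero continuous homomorphism $\lambda_0\colon T(\Q_p)\to\Z_p$, an integer $n_0$, and for every $n$ a prime $\ell_n\nmid pNc$ and a continuous homomorphism $\alpha_n\colon T(\Q)\backslash T(\A)/T(\R)\to\Z/p^n$ such that:
\begin{enumerate}[(i)]
\item $\ell_n$ splits completely in $H_\chi$, and $a_{\ell_n}-2$ converges in $\Z_p$ to some $\mathcal E\neq0$;
\item $\alpha_n$ is unramified outside $p\ell_n$ and restricts to $\lambda_0\bmod p^n$ on $T(\Q_p)$;
\item $\alpha_n(T(\Z_{\ell_n}))$ has index at most $p^{n_0}$ in $\Z/p^n$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\gamma_1$ be the generator of $\Gamma_1$ and put $\upsilon=\gamma_1/\sigma\gamma_1\in\OO_K^\times$.
Let $\mathcal G$ be the absolute Galois group of $H_\chi(\mu_{p^\infty})$.
This field is abelian over $K$ and $\upsilon$ is not a root of unity, so the Kummer character $\phi\colon\mathcal G\to\Z_p$ of $\upsilon$ is non-zero.
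Its kernel is thus nowhere dense.
The curve $E$ has no complex multiplication, so by Serre's open image theorem $\mathcal G$ acts on the Tate module through an open subgroup of $\mathrm{SL}_2(\Z_p)$.
Hence there is $g\in\mathcal G$ with $\phi(g)\neq0$ whose trace on the Tate module is different from $2$.

By Chebotarev's theorem there is a prime $\ell_n\nmid pNc$ with a Frobenius that agrees with $g$ on $H_\chi(\mu_{p^n},\upsilon^{1/p^n},E[p^n])$.
Then (i) holds and $\ell_n\equiv1\bmod p^n$.
Put $b=\ord_p\phi(g)$.
Under $T(\Z_{\ell_n})\cong\Z_{\ell_n}^\times$ the element $\gamma_1$ corresponds to $\upsilon$.
So there is a surjection $d_n\colon T(\Z_{\ell_n})\to\Z/p^n$ with $d_n(\gamma_1)=p^b$.

Let $\lambda_1\colon T(\Q_p)=T(\Z_p)\to\Z_p$ be a continuous surjection.
Its kernel is finite, so $\lambda_1(\gamma_1)\neq0$.
The character $p^b\lambda_1-\lambda_1(\gamma_1)d_n$ of $\prod_\ell T(\Z_\ell)$ with values in $\Z/p^n$ kills $\gamma_1$.
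It thus defines a character of a subgroup of index $h=\#\mathrm{Cl}^+_1$ of $T(\Q)\backslash T(\A)/T(\R)^+$.
Let $\alpha_n$ be its composition with the $2h$-th power map.
Then (ii) and (iii) hold with $\lambda_0=2hp^b\lambda_1$ and $n_0=\ord_p(2h\lambda_1(\gamma_1))$.
\end{proof}

\begin{Thm}\label{anti}
For every ring class character $\chi$ of conductor prime to $pN$ we have
\[
\LL_K(\chi;0,u)=C_K\,J_\chi^-J_{\chi^{-1}}^-\,u^2+O(u^3).
\]
\end{Thm}
\begin{proof}
Let $R$ be the ring of the split case over $K$.
Let $\OO$ be the ring of integers of a finite extension of $\Q_p$ containing $C_K$ and the values of $\chi$.
Put $S=\OO[[X]]$, $\omega_n=(1+X)^{p^n}-1$ and $\Psi_n=\chi\cdot(1+X)^{\alpha_n}$, a character with values in $S/\omega_n$.
Consider the elements
\[
\LL_{c\ell_n}(\Psi_n^{\pm1})\in(R\widehat\otimes S)/\omega_n\quad\text{and}\quad\theta_{c\ell_n}(\Psi_n^{\pm1})(x_0)\in S/\omega_n.
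\]
The first is formed over $K$ and the second over $\Q$.
The rings $R\widehat\otimes S$ and $S$ are compact, and $\omega_n$ tends to $0$.
After choosing lifts and passing to a subsequence, these elements converge to limits $\LL^\pm$ and $\Theta^\pm$.
We pass to further subsequences without comment.

Since $\lambda_0$ is a non-zero multiple of $\lambda^-$, there is a parameter $s$ of $\Qb[[X]]$ with $(1+X)^{\lambda_0}=\exp(s\lambda^-)$.
Let $Z(u,s)\in\Qb[[u,s]]$ be the restriction of $\LL^+$ to $(u_+,u_-)=(0,u)$.
We compute $Z$ on four lines.

\textit{The lines $u=\mp s$.}
Let $R'$ be the largest quotient of $R\widehat\otimes S$ in which $\kappa\cdot(1+X)^{\lambda_0}$ is trivial on $\OO_p^\times$.
The character $\Psi_n$ is trivial on $p\in K_p^\times$.
Lemma \ref{formal}(c) over $R'/\omega_n$ gives in the limit
\[
\LL^+=(1-\kappa(p)^{-1})\LL^\flat\quad\text{in }R'.
\]
At the point $(x_0,X=0)$ each $\LL^\flat_{c\ell_n}(\Psi_n)$ is a global zeta integral for $\pi_K\otimes\chi$ at the centre.
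It vanishes because $L(E/K,\chi,1)=0$.
So $\LL^\flat$ vanishes at this point, and \eqref{flat} gives $Z(-s,s)=O(s^3)$.
The same argument shows that $\LL^-$ is $O(s^3)$ on the line $u=s$.
By Lemma \ref{formal}(b), $\LL^-$ is a unit multiple of $\LL^+$, so $Z(s,s)=O(s^3)$.
Hence there is $A\in\Qb$ with
\begin{equation}\label{cone}
Z(u,s)=A(u^2-s^2)+\text{terms of degree at least three}.
\end{equation}

\textit{The line $s=0$.}
Apply Lemma \ref{formal}(a) to the two primes above $\ell_n$.
In the limit we get
\begin{equation}\label{szero}
Z(u,0)=(\mathcal E^2+O(u))\,\LL_K(\chi;0,u).
\end{equation}

\textit{The line $u=0$.}
Specialize $1+X$ to a root of unity of order $p^i$ with $n_0<i\leq n$.
Then $\Psi_n$ becomes a ring class character of sign $\epsilon$ and prime-to-$p$ conductor exactly $c\ell_n$.
By Propositions \ref{interpolation} and \ref{waldspurger} the difference
\[
\LL_{c\ell_n}(\Psi_n)(x_0)-C_K\big(\theta_{c\ell_n}(\Psi_n)\theta_{c\ell_n}(\Psi_n^{-1})\big)(x_0)
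\]
vanishes at all these points.
After clearing the denominator of $C_K$, it is divisible by $\omega_n/\omega_{n_0}$, which tends to $0$.
Thus $Z(0,s)=C_K\Theta^+\Theta^-$.

Modulo $(X^2,p^n)$, the function $f_{\Psi_n}$ specializes at $x_0$ to $1+X\lambda_0$.
The measures $\mu_0$ have total mass zero, so
\[
\theta_{c\ell_n}(\Psi_n)(x_0)\equiv X\sum_t\chi(t)\,\mu_0(tg_{c\ell_n},D_{c\ell_n})(\lambda_0)\mod(X^2,p^n).
\]
By \eqref{norm} and \eqref{thetaJ} this gives $\Theta^+=\mathcal EJ_\chi^-s+O(s^2)$.
Likewise $\Theta^-=-\mathcal EJ^-_{\chi^{-1}}s+O(s^2)$.
Comparing with \eqref{cone} we find $A=C_K\mathcal E^2J_\chi^-J^-_{\chi^{-1}}$.
Since $\mathcal E\neq0$, the claim follows from \eqref{szero}.
\end{proof}

\section{Algebraicity}\label{algebraicity}
From now on $\chi^4=1$.
We fix the quadratic model $(F,\eta)$ constructed before Lemma \ref{Kzero}, together with $\xi$, $\eta'$ and $\theta_0$.
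We compare the formulas of the last section with a formula involving a Heegner point.

\subsection{Heegner points}
We first extract a square root of the $p$-adic $L$-function.
We need this over $F$ and over $L$.

\begin{Lem}\label{square}
Let $(F,\eta)$ be any pair as in Lemma \ref{twists}, with auxiliary characters $\xi$ and $\eta'$.
Let $M$ and $M'$ be the extensions cut out by $\eta\eta'$ and $\xi\eta'$, and put $\psi=\eta\circ\Nm_{M/F}$ and $\psi'=\xi\circ\Nm_{M'/F}$.
Then $\theta(\psi')(x_0)\in\Q^\times$, $\theta(\psi)\in\bigcap_\p\mathfrak a_\p$, and
\[
\LL_F(\eta)=\kappa(b_{M'}/b_M)\,\LL_F(\xi)\,\big(\theta(\psi)/\theta(\psi')\big)^2\quad\text{in }\widehat R.
\]
\end{Lem}
\begin{proof}
Both $M$ and $M'$ are CM fields in which the primes dividing $N$ split.
The primes above $p$ are inert in $M$ and ramified in $M'$.
So the theta elements of the definite case are defined.
The characters $\psi$ and $\psi'$ are quadratic.
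By Proposition \ref{waldspurger} and \eqref{artin} we have for $x\in\XX\cup\{x_0\}$
\begin{align*}
\theta(\psi)(x)^2&=C\,\Omega'_F(x)\,\kappa_x(b_M)\,L^*(x,\eta)L^*(x,\eta'),\\
\theta(\psi')(x)^2&=C\,\Omega'_F(x)\,\kappa_x(b_{M'})\,L^*(x,\xi)L^*(x,\eta').
\end{align*}
Hence $\theta(\psi')(x_0)\neq0$, and this number is rational because $\mu_0$ is.
By Proposition \ref{interpolation} the asserted identity, multiplied by $\theta(\psi')^2$, holds on $\XX$ and hence everywhere.
Finally, $\psi_p=1$, so $f_\psi=\kappa\circ\Nm$.
Modulo $\mathfrak a_\p$ this function is fixed by the stabilizer of the lattice $\OO_{M,\p}$, and Lemma \ref{spherical} applies.
\end{proof}

We return to the quadratic model.
For a quadratic character $\phi$ of $F$ let $E^\phi$ be the $\phi$-eigenspace in $E(\overline F)\otimes\Q$.
We have $E^\eta\subseteq E(H_\chi)\otimes\Q\subseteq E(\Q_{p^2})\otimes\Q$.

\begin{Pro}\label{heegner}
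There is a point $Q\in E^\eta$, non-zero if and only if $L'(E/K,\chi,1)\neq0$, such that $y=\log_EQ$ satisfies
\[
\LL_F(\eta;u_+,u_-)=C_F|\theta_0|^2(y^+u_++y^-u_-)^2+\text{terms of degree at least three}.
\]
\end{Pro}
\begin{proof}
Let $M$, $\psi$ and $\psi'$ be as in Lemma \ref{square}, and let $\tau_M\in\mathcal H$ be a fixed point of $M^\times$.
Under the \v Cerednik--Drinfeld uniformization of Section \ref{infinitesimal} the pairs $(\tau_M,tg_\cc)$ form a Galois orbit of CM points of conductor $\cc$ on $\mathcal S$ (see \cite{Mok1}, Section 4, and \cite{FG2}, Section 3.2).
Therefore
\[
\sum_t\psi(t)\,j(\tau_M,tg_\cc,D_\cc)=\log_EQ_M,
\]
where $Q_M\in E^\eta\oplus E^{\eta'}$ is a non-zero rational multiple of the $\psi$-component of a Heegner point.

By the Gross--Zagier formula (\cite{YZZ}, in the explicit form of \cite{CST}), $Q_M\neq0$ if and only if $L'(E/M,\psi,1)\neq0$.
This derivative equals $L'(E/K,\chi,1)L(E/F,\eta',1)$, and the second factor is non-zero.
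The twist of $E/F$ by $\eta'$ has multiplicative reduction at $p$ and non-zero central value, so $E^{\eta'}=0$ by \cite{Zhang}, Theorem A.
Hence $Q_M\in E^\eta$, and $\log_EQ_M\in F_p$.

By Lemmas \ref{unique} and \ref{derivative}, the derivative of $\theta(\psi)$ with respect to $u_\pm$ at the origin is $(\Tr_{k/F_p}\log_EQ_M)^\pm=2(\log_EQ_M)^\pm$.
The claim follows from Lemmas \ref{square} and \ref{Kzero}, with $Q=2Q_M/\theta(\psi')(x_0)$.
\end{proof}

\subsection{Comparison of the two fields}
We can now eliminate the $p$-adic $L$-functions.

\begin{Pro}\label{minus}
For both signs we have $J_\chi^\pm J_{\chi^{-1}}^\pm=|\theta_0|^2(y^\pm)^2$.
\end{Pro}
\begin{proof}
For the plus sign, compare Propositions \ref{parallel} and \ref{heegner}.
If $\chi^2=1$, then $F=K$, and for the minus sign we compare Theorem \ref{anti} with Proposition \ref{heegner}.

Let $\chi$ have order four.
The field $L=KF$ has two primes $\p_1,\p_2$ above $p$.
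We identify both completions with $F_p=\Q_{p^2}$.
The two resulting embeddings of $K$ are conjugate, and we let $\p_1$ correspond to the fixed one.
Write $\mathbf u=(u_+,u_-)$ and $\mathbf u^\sigma=(u_+,-u_-)$.
The maps of Lemma \ref{functorial} for $F\subseteq L$ and $K\subseteq L$ send the four variables of $L$ to $(\mathbf u,\mathbf u)$ and $(\mathbf u,\mathbf u^\sigma)$, respectively.

The characters $\chi$ and $\eta$ have the same restriction $\eta_L$ to $L$.
It is quadratic, and $\pi_L\otimes\eta_L$ has root number $(-1)^2$.
By Lemma \ref{square}, $\LL_L(\eta_L)$ is a unit times the square of an element of $\mathfrak a_{\p_1}\cap\mathfrak a_{\p_2}=\mathfrak a_{\p_1}\mathfrak a_{\p_2}$.
The quadratic term of this element is a bilinear form
\[
\beta(\mathbf u,\mathbf v)=\beta_{++}u_+v_++\beta_{+-}u_+v_-+\beta_{-+}u_-v_++\beta_{--}u_-v_-.
\]
We write $\sim$ for equality up to a unit, and apply Corollary \ref{factorization} to $F\subseteq L$, to $\sigma\colon F\to F$ and to $K\subseteq L$.
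Together with Lemma \ref{formal}(b) this gives
\begin{align*}
\LL_L(\eta_L;\mathbf u,\mathbf u)&\sim\LL_F(\eta;\mathbf u)\,\LL_F(\eta^\sigma;\mathbf u)\sim\LL_F(\eta;\mathbf u)\,\LL_F(\eta;\mathbf u^\sigma),\\
\LL_L(\eta_L;\mathbf u,\mathbf u^\sigma)&\sim\LL_K(\chi;\mathbf u)\,\LL_K(\chi^{-1};\mathbf u)\sim\LL_K(\chi;\mathbf u)^2.
\end{align*}
By Proposition \ref{heegner}, the first line shows that $\beta(\mathbf u,\mathbf u)$ is a non-zero constant times $(y^+)^2u_+^2-(y^-)^2u_-^2$.
By the second line, $\beta(\mathbf u,\mathbf u^\sigma)$ is a non-zero constant times the quadratic term of $\LL_K(\chi)$.
The coefficients of $u_+^2$ and $u_-^2$ in that term are given by Proposition \ref{parallel} and Theorem \ref{anti}.
So the three vectors
\[
\big((y^+)^2,(y^-)^2\big),\qquad(\beta_{++},-\beta_{--}),\qquad\big(J_\chi^+J^+_{\chi^{-1}},\,J_\chi^-J^-_{\chi^{-1}}\big)
\]
agree up to non-zero scalars.
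If $Q=0$, we are done.
Otherwise $Q\in E^\eta$ and $\sigma Q\in E^{\eta^\sigma}$ are linearly independent, so $y^+=\log_E(Q+a_p\sigma Q)\neq0$.
The formula for the plus sign then shows that the scalar relating the outer vectors is $|\theta_0|^2$.
\end{proof}

\subsection{The main theorem}
It remains to take square roots.

\begin{Thm}\label{mainthm}
Let $\chi$ be a ring class character of $K$ of conductor prime to $pN$ with $\chi^4=1$.
\begin{enumerate}[(a)]
\item The point $P_\chi$ lies in $E(H_\chi)\otimes\Q(\chi)$.
\item The group $\Gal(H_\chi/K)$ acts on $P_\chi$ through $\chi$ or through $\chi^{-1}$.
\item We have $P_\chi\neq0$ if and only if $L'(E/K,\chi,1)\neq0$.
\end{enumerate}
\end{Thm}
\begin{proof}
Put $\zeta=w_E\chi(\NN)$.
By Lemma \ref{symmetry} and Proposition \ref{minus} we have
\[
(J_\chi^\pm)^2=\pm\zeta|\theta_0|^2(y^\pm)^2.
\]
By Lemma \ref{Kzero}, $\zeta|\theta_0|^2=\pm\theta_0^2$ is the square of some $b\in\Q(i)^\times$.
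As $b\overline b=|\theta_0|^2$, we have $b=\zeta\overline b$.
Changing the signs of $b$ and $i$ if necessary, we get $J_\chi^+=by^+$ and $J_\chi^-=iby^-$.
Lemma \ref{symmetry} then gives $J^+_{\chi^{-1}}=\overline b\,y^+$ and $J^-_{\chi^{-1}}=\overline{ib}\,y^-$.
These four equations are the images, under the two embeddings of $\Q(i)$ into $\Qb$, of the plus and minus parts of an identity in $\Q_{p^2}\otimes_\Q\Q(i)$.
Since $\log_E$ is injective, that identity reads
\begin{equation}\label{final}
P_\chi=\frac b2\big((Q+Q')+i(Q-Q')\big),\qquad Q'=a_p\,\sigma Q.
\end{equation}
This proves (a).
The right side vanishes only if $Q+Q'=Q-Q'=0$, so (c) follows from Proposition \ref{heegner}.

If $\chi^2=1$, then $Q$ and $Q'$ both lie in the $\chi$-eigenspace, which gives (b).
Otherwise let $\rho\in\Gal(H_\chi/F)$ be the element with $\eta(\rho)=1$ and $\eta^\sigma(\rho)=-1$.
Then $\sigma\rho$ generates $\Gal(H_\chi/K)$.
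It maps $Q$ to $a_pQ'$ and $Q'$ to $-a_pQ$.
By \eqref{final} it acts on $P_\chi$ by $a_pi=\chi(\sigma\rho)^{\pm1}$.
\end{proof}

\begin{Cor}\label{maincor}
Let $c$ be prime to $pN$ and let $H_c$ be the narrow ring class field of $K$ of conductor $c$.
Suppose that $\mathrm{Cl}^+_c$ is killed by $4$.
Then, for either sign $\epsilon$, every Stark--Heegner point $P_t$ of conductor $c$ lies in $E(H_c)\otimes\Q$.
If $\mathrm{Cl}^+_c$ is killed by $2$, then the Shimura reciprocity law $\operatorname{rec}(t')P_t=P_{t't}$ holds as well.
\end{Cor}
\begin{proof}
The element of trace zero in $T(\Q)$ has negative determinant.
It acts on $\mu$, and hence on $j$, by $\epsilon$.
So $\sum_t\chi(t)P_t=0$ for the characters $\chi$ of $\mathrm{Cl}^+_c$ of sign $-\epsilon$.
For the characters of sign $\epsilon$ this sum lies in $\Z[\chi]P_\chi$ by the norm relations.
Both claims now follow from Theorem \ref{mainthm} by Fourier inversion.
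\end{proof}

\end{document}
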